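# The Kesten–Stigum threshold is a barrier for linear-time, small-space algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

Community recovery in sparse stochastic block models is conjectured to be computationally hard below the Kesten–Stigum (KS) threshold. We prove an unconditional lower bound at exactly this threshold, in a general model of computation. Fix any prior on the communities and any sufficiently large constant degree. Below the KS threshold, no algorithm that runs in linear time and has $o(n\log n)$ bits of memory achieves weak recovery. This holds even with adaptive random access to the graph and $o(n)$ bits of arbitrary advice about the communities. Above the threshold, linear time and $O(n)$ bits of memory are known to suffice, given an arbitrarily small constant fraction of the labels.

The proof has three components:

1. A robust non-reconstruction theorem on trees, for observers who may correlate their measurements of different leaves.
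2. A structure theorem saying that a small-space computation constrains the edges only through a coloring, which is known to the time intervals that read them.
3. An expansion argument showing that these colorings can never start to correlate with the communities.

## 1 Introduction

**Definition 1.1 (Block model).** Let $\pi$ be a positive distribution on $[q]$, let $d>0$, and let $\mathrm M$ be a symmetric nonnegative matrix with $\mathrm M\pi=\mathbf 1$. To sample $(x,G)\sim\mathrm{SBM}_n(\mathrm M,\pi,d)$, draw independent labels $x_v\sim\pi$ and include each edge $uv$ with probability $\mathrm M(x_u,x_v)d/n$. The *advantage* of a set $W\subseteq[n]$ is
$$\operatorname{adv}(W)=\max_{a\in[q]}\frac1n\Big|\sum_{v\in W}\big(\mathbf 1[x_v=a]-\pi_a\big)\Big|.$$

Weak recovery asks for a set of constant advantage. If a labeling is correlated with $x$, one of its classes is such a set.

**The computational threshold.** Let $\lambda_2$ be the second largest eigenvalue of $\mathrm M\operatorname{diag}(\pi)$ in absolute value. Decelle, Krzakala, Moore & Zdeborová [DKMZ11] predicted that efficient weak recovery is possible above the KS threshold $d\lambda_2^2=1$ and impossible below it.

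The positive half is well understood [BLM15, AS18]. Mohanty, Raghavendra & Wu [MRW24] showed that it survives $\Omega(n)$ adversarial edge corruptions, for any constant number of communities.

The negative half has to be a statement about computation. In the symmetric model with $q\ge11$ and $d$ large, exhaustive search succeeds strictly below the threshold [BMNN16]. The existing evidence for hardness concerns algorithms of a prescribed form, such as low-degree polynomials. We ask: *can the KS threshold be derived from a bound on resources alone?*

**The model.** We use the standard model for time–space lower bounds, the multiway branching program [BC82].

**Definition 1.2.** An algorithm with $T$ *probes*, $S$ *bits of memory* and $A$ *bits of advice* works as follows.

- Its initial memory is a function of an $A$-bit string, which may depend arbitrarily on $(x,G)$.
- In each of $T$ steps, it chooses a vertex as a function of its memory and receives the neighbors of that vertex. It then updates its memory as a function of the old memory and the answer.
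- Its output $W$ is a function of its final memory.

All these functions are arbitrary. They may depend on $n$, on the step, and on a free random string.

This covers every word RAM that runs in time $T$ with $S$ bits of workspace and read-only access to sorted adjacency lists.

**Theorem 1.3 (Main theorem).** *For every $\pi$ there is $d_0$ with the following property. Let $d\ge d_0$ and $d\lambda_2^2<1$. For all $r,\varepsilon>0$ there is $\delta>0$ such that, for all large $n$, every algorithm with $rn$ probes, $\delta n\log n$ bits of memory and $\delta n$ bits of advice satisfies*
$$\Pr[\operatorname{adv}(W)>\varepsilon]\le\varepsilon .$$

The degree $d_0$ does not depend on $r$ or on the distance to the threshold. The memory bound is optimal up to the constant $\delta$, since $O(n\log n)$ bits are enough to store the graph and search exhaustively. The threshold is also optimal, by the following essentially known fact [MP03, KMS14], which we prove in Appendix A.

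**Proposition 1.4.** *If $d\lambda_2^2>1$, there is $\varepsilon>0$ such that for every $\delta>0$, some algorithm with $O(n)$ probes, $O(n)$ bits of memory and $\delta n$ bits of advice has advantage at least $\varepsilon$ with high probability.*

So for $d\ge d_0$, the KS threshold is exactly the point at which a linear-time, small-space algorithm becomes able to amplify a small hint.

**Remark 1.5 (Scope).** Theorem 1.3 does not cover small degrees or general polynomial time. Without advice, the known algorithms near the threshold take time of order at least $n\log n$, which is also outside its range. It is the advice that makes the threshold visible in linear time.

### 1.1 Related work

**Evidence for hardness.** Low-degree polynomials fail below the KS threshold for detection [HS17] and for recovery [SW25]. Ding, Hua, Slot & Steurer [DHSS25] derive hardness of recovery from a low-degree conjecture. We know of no earlier unconditional lower bound at this threshold for a general model of computation. On the algorithmic side, [MRW24] builds on [DdNS22]; see [HHMRS26] for later progress.

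**Memory lower bounds.** Lower bounds for planted and related graph problems are known for communication protocols, streams and random queries [RWYZ21, FMW25, GHPS26, GHP26]. In those models the algorithm does not choose which parts of the input it sees together. With adaptive random access, the method of Borodin & Cook [BC82] needs the output to be longer than the memory, which fails here. The methods of Ajtai [Ajt05] and Beame, Saks, Sun & Vee [BSSV03] give slightly superlinear bounds for problems such as element distinctness and quadratic forms.

**Side information.** The role of the KS threshold in amplifying weak information goes back to Janson & Mossel [JM04] on trees. For block models see [KMS14, ZMZ14].

**Borrowed tools.** Cutting a computation into time intervals is standard [BC82, Ajt05, BSSV03]. Our colorings adapt the density-restoring partitions of Göös, Pitassi & Watson [GPW17], a version of which is applied to matchings in [FMW25]. Encoding neighborhoods by edge colors follows Bordenave & Caputo [BC15].

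### 1.2 Organization

Section 2 outlines the proof and Section 3 fixes notation. Section 4 proves the result on trees. Section 5 studies which edges the algorithm reads together, and Section 6 describes what it can remember about them. Section 7 proves Theorem 1.3.

## 2 Technical overview

Cut the computation into a large constant number of *windows*. Reveal the memory between windows, and reveal which windows read which edges. This costs only $o(n\log n)$ bits. However, different windows read overlapping sets of edges, so the revealed information does not factor over disjoint parts of the input.

### 2.1 From memory to colorings

Consider the edges read only by windows in a set $Q$. Given everything else, the constraints on these edges are known to the windows in $Q$. A density increment argument replaces the constraints by a coloring with at most $\sqrt n$ colors, within which the edges behave as if randomly rewired.

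This argument needs a uniformly random matching. We therefore apply it to a small random set of *blank* edges, which carry no signal. The algorithm does not see which edges are blank, so conclusions about blank edges transfer to the others by reweighting.

### 2.2 From colorings to trees

Consider an observer who sees few of the edges at distance $R$ from a vertex. We rewire the edges it does not see. Its knowledge of the vertex then comes from a product of beliefs about the leaves of a tree, one belief for each color class.

These beliefs may be correlated adversarially. We show that below the KS threshold they still say almost nothing about the root, unless a $K^{-R}$ fraction of them are noticeably biased. Here $K$ does not depend on $d$. If that many are biased, we call the tree *exposed*.

### 2.3 Exposure cannot start

The colorings at the leaves are themselves computed by an observer, namely the windows that read those leaves. By expansion, this observer sees only about a $d^{-R/2}$ fraction of the edges a further $R$ steps away. So a tree can be exposed only if many of the trees hanging from its leaves are exposed.

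We apply this twice and use expansion once more. The density $\Phi_s$ of exposed trees after $s$ probes then satisfies
$$\Phi_{s+1}\le K^R\big(\Phi_s^2+d^{-R/2}\big).$$
This fails with only exponentially small probability, which pays for a union bound over all probes and all advice strings. For large $d$, it keeps $\Phi_s$ small throughout.

## 3 Preliminaries

**Block model notation.** Let $\phi(a)\in\mathbb R^{q-1}$ list the values at $a$ of the nontrivial eigenfunctions of $\mathrm M\operatorname{diag}(\pi)$, chosen orthonormal in $L^2(\pi)$. Then
$$\mathbb E_\pi\phi=0,\qquad \mathbb E_\pi\phi\phi^{\top}=I,\qquad \mathrm M(a,b)=1+\langle\phi(a),\Lambda\phi(b)\rangle,\qquad\|\Lambda\|=|\lambda_2|.$$
A distribution $p$ on $[q]$ with $\mathbb E_p\phi=\beta$ satisfies $p(a)=\pi_a(1+\langle\phi(a),\beta\rangle)$. In particular $\operatorname{adv}(W)\le\frac1n|\sum_{v\in W}\phi(x_v)|$. Put $B=\max_a|\phi(a)|\ge1$.

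Fix $\lambda\in(|\lambda_2|,d^{-1/2})$ and put $\kappa=d\lambda^2<1$. Fix $\sigma\in(0,\frac12]$ with $|\lambda_2|/(1-\sigma)\le\lambda$. A *kernel* is a function $1+\langle\phi(a),\Lambda'\phi(b)\rangle$ with $\Lambda'$ symmetric and $\|\Lambda'\|\le\lambda$. We take $d_0$ large enough that all kernels have values in $[\frac12,2]$. The constant $1$, the matrix $\mathrm M$, and $\mathrm M'=(\mathrm M-\sigma)/(1-\sigma)$ are kernels.

**Parameters.** The letters $K,c$ denote positive constants that depend *only on $\pi$* and may change from line to line. Given $d,\mathrm M,r,\varepsilon$, we choose a large integer $R$ and then let $n\to\infty$. Thus any factor $e^{o(R)}$, even one depending on $d$ or $r$, can be absorbed into $K^R$.

By a diagonal argument and by fixing the random string, it suffices to treat deterministic algorithms with $o(n\log n)$ bits of memory and $o(n)$ bits of advice. We analyze each advice string separately, so that the computation is a function of the graph.

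**Half-edges and blank edges.** We work with the multigraph that has $\mathrm{Poisson}(\mathrm M(x_u,x_v)d/n)$ edges between $u$ and $v$, with half this rate for loops. It is simple with probability bounded away from zero, uniformly in $x$. Conditioned on being simple, it is within $o(1)$ of the block model in total variation.

Order the half-edges at each vertex at random. The graph is then a degree sequence $D$ together with a matching $\mathfrak m:h\mapsto\bar h$ of the half-edges. Write $v(h)$ for the vertex of $h$, and put $x_h=x_{v(h)}$.

Mark each edge $uv$ *blank* independently with probability $\sigma/\mathrm M(x_u,x_v)$. The marks are used only in the analysis. With $m_x=\frac1n\sum_v\phi(x_v)$, the joint law of labels, graph and marks is a function of $D$ times
$$\prod_v\pi_{x_v}\cdot e^{-\frac{dn}2\langle m_x,\Lambda m_x\rangle}\prod_{uv\text{ blank}}\sigma\prod_{uv\text{ not blank}}(1-\sigma)\mathrm M'(x_u,x_v).\tag{1}$$
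So, given everything else, the blank half-edges are matched uniformly.

We also give each vertex one unmatched *dummy* half-edge. For functions on all half-edges, we write $\langle f,g\rangle=\frac1n\sum_hf(h)g(h)$ and $\|f\|_p^p=\frac1n\sum_h|f(h)|^p$.

**Typical graphs.** Put $w_v=\max(1,\deg(v)/2d)$, and let $P_{uv}=\mathbf 1[u\sim v]/(dw_uw_v)$. With probability $1-o(1)$ the block model is *typical*, meaning:

- **(T1)** The empirical law of labeled neighborhoods of each fixed radius is within $o(1)$ of the broadcast process on a $\mathrm{Poisson}(d)$ Galton–Watson tree. In particular $m_x=o(1)$, and $o(n)$ vertices are near short cycles.
- **(T2)** $\sum_ve^{\deg v}=O(n)$.
- **(T3)** $\|P-\frac1n\mathbf 1\mathbf 1^\top\|\le K/\sqrt d$.

The first two properties are standard. The third follows from Le, Levina & Vershynin [LLV17, Theorem 2.1], which says the following. Take a graph with independent edges and $\bar d=\max np_{uv}$. Reduce arbitrarily the weights of edges at any $10n/\bar d$ vertices, and let $d'$ be the resulting maximum degree. With probability $1-1/n$, the reweighted adjacency matrix is within $O(\sqrt{\bar d}+\sqrt{d'})$, in operator norm, of the expected adjacency matrix.

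We apply this given $x$, to the vertices of degree above $2d$. The expected adjacency matrix is within $K\sqrt d$ of $\frac dn\mathbf 1\mathbf 1^\top$, because $|\lambda_2|\le d^{-1/2}$.

**Approximate inequalities.** Write $X\lesssim Y$ if, for every $\gamma>0$,
$$\Pr[\text{the graph is typical and }X>Y+\gamma]\le e^{-\Omega(n)},$$
uniformly in the advice string and the time step. Write $X\approx Y$ if this holds in both directions. Such statements survive a union bound over $2^{o(n)}$ choices. When both sides are bounded, they also survive averaging over the marks, by Markov's inequality.

**Local functions.** A *decoration* assigns to each half-edge a symbol from a fixed finite alphabet. The *tree behind $h$* is the decorated tree of nonbacktracking walks from $v(h)$ whose first step is not $h$. Vertices of degree above $R^3$ are not expanded in this tree. A *local function* of $h$ is a function of the symbol of $h$ and a bounded-depth part of this tree.

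We allow bounded real symbols when the dependence on them is Lipschitz, since they can be rounded.

## 4 Broadcasting under rectangle observations

Consider a finite rooted tree of depth at most $R$ with a kernel on each edge. Its *leaves* are the vertices at depth exactly $R$, and the *height* of a vertex is $R$ minus its depth. The tree is *regular* if every vertex has at most $R^2d^j$ descendants $j$ levels below it, for all $j$.

In the broadcast process, the root has law $\pi$. A child of a vertex labeled $a$ gets label $b$ with probability $\pi_b$ times the kernel at $(a,b)$.

A *rectangle* is a nonzero function $\ell(x)=\prod_y\ell_y(x_y)$ of the leaf labels, with nonnegative factors. For a vertex $u$, run the broadcast process on the subtree of $u$ and reweight it by the factors below $u$. Let $\beta_u=\beta_u(\ell)$ be the resulting mean of $\phi(x_u)$. Put
$$\tau=\exp(-R^{2/3}).$$

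**Proposition 4.1.** *There is $K_1=K_1(\pi)$ such that the following holds for $d\ge d_0$ and large $R$, with $\rho=K_1^{-R}$. Every regular tree has a function $\psi\ge0$ of the leaf labels, with $\mathbb E\psi\le e^{-R^2}$, such that*
$$|\beta_{\rm root}(\ell)|\le\frac\tau4+B\,\frac{\mathbb E[\psi\ell]}{\mathbb E[\ell]}$$
*for every rectangle $\ell$ that has $|\beta_y|>\tau$ at no more than $\rho d^R$ leaves $y$.*

### 4.1 Observations

An *observation* is a finite family of rectangles summing to $1$. Given $x$, it returns $\ell$ with probability $\ell(x)$. We consider bounded functions $F(\ell)$ that are unchanged by scaling $\ell$. Let $\mathcal E_u[F]$ be the supremum of $\mathbb EF$ over all observations of the subtree of $u$ and all root laws $p$ with $\pi/2\le p\le2\pi$.

**Lemma 4.2.**

*(a) Fix a root law and $F\ge0$. There is $\psi\ge0$ with $F(\ell)\mathbb E\ell\le\mathbb E[\psi\ell]$ for all rectangles, such that $\mathbb E\psi$ is the supremum of $\mathbb EF$ over observations.*

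*(b) For each child $i$ of $v$, let $F_i\ge0$ depend on the factors below $i$. For every observation, $\mathbb E[\prod_iF_i\mid x_v=a]\le\prod_i\sup\mathbb EF_i$. Here the $i$-th supremum is over observations of the subtree of $i$, with root law that of $x_i$ given $x_v=a$.*

*Proof.* For a function $f\ge0$ of the leaf labels, let $\Theta(f)$ be the supremum of $\sum_\ell F(\ell)\mathbb E\ell$ over decompositions of $f$ into rectangles. Then $\Theta$ is finite, nonnegative, concave and homogeneous. A supergradient at $f\equiv1$ gives (a).

For (b), apply (a) to each child, multiply the inequalities, and sum over the rectangles of the observation. The subtrees are independent given $x_v$. ∎

Fix a vertex $v$ and an observation of its subtree, and condition on $x_v=a$. Let $\Lambda_i$ be the matrix on the edge to child $i$. Put
$$z_i=1+\langle\phi(a),\Lambda_i\beta_i\rangle\in[\tfrac12,2],\qquad X=\sum_i\Lambda_i\beta_i,\qquad \tilde X=\sum_i\frac{\Lambda_i\beta_i}{z_i},\qquad V=\lambda^2\sum_i|\beta_i|^2 .$$
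By Bayes' rule, the posterior of $x_v$ at $b$ is proportional to
$$\pi_b\prod_i\big(1+\langle\phi(b),\Lambda_i\beta_i\rangle\big)=\pi_b\,e^{\langle\phi(b),X\rangle\pm KV}.$$
Therefore
$$|\beta_v-X|\le K\big(\min(|X|^2,|X|)+V\big),\qquad|\tilde X-X|\le KV,\qquad|\beta_v|^2\le K(|\tilde X|^2+V).\tag{2}$$
The last bound also uses $|\beta_v|\le B$.

Dividing by $z_i$ changes the law of subtree $i$ to the one with root law $\pi$, independently of the other subtrees. Summing over rectangles, we get $\mathbb E[\beta_i/z_i]=0$, and the summands of $\tilde X$ are orthogonal:
$$\mathbb E|\tilde X|^2=\sum_i\mathbb E\,|\Lambda_i\beta_i/z_i|^2.\tag{3}$$

Finally, fixing the leaves outside subtree $i$ induces an observation of that subtree. Hence $\mathbb E[F_i\mid x_v=a]\le\mathcal E_i[F_i]$, also for signed $F_i$.

**Lemma 4.3.** *Given $x_v=a$, we have $\mathbb E|\beta_v|^2\le K_2\mathbb EV$ for some $K_2=K_2(\pi)\ge 1$. If $v$ has at most $R^3$ children, then also*
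$$\mathbb E|\beta_v|^2\le(1+1/R)\,\mathbb EV+R^4\Pr\big[\max_i|\beta_i|>R^{-6}\big].$$

*Proof.* The first bound follows from (2) and (3).

For the second, suppose that all $|\beta_i|\le R^{-6}$. Then $z_i=1\pm R^{-6}$. Also $|\beta_v-\tilde X|\le KR^3V\le\gamma\sqrt V$ with $\gamma=KR^{-3/2}$. Hence $|\beta_v|^2\le(1+\gamma)|\tilde X|^2+2\gamma V$. Take expectations and use (3). The complementary event contributes at most $KR^3$ times its probability. ∎

### 4.2 From second moments to tails

**Lemma 4.4.** *There is $K_0=K_0(\pi)\ge1$ such that the following holds with $\mu=K_0\lambda\le\frac12$. Suppose each vertex $u$ lying $j_1+j_2$ levels below $v$ satisfies $\mathcal E_u[|\beta_u|^2-f_u]\le0$, where $0\le f_u\le\mu^{-2j_1}$ depends on the factors below $u$. Put $g=\mu^{2j_1}\sum_uf_u$. Then for every $\zeta>0$,*
$$\mathcal E_v\big[\mathbf 1\{|\beta_v|>\zeta,\ g\le1\}\big]\le K\exp(-c\,\zeta\mu^{-j_2}).$$

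*Proof.* Let $g_w$ be the part of $g$ coming from the subtree of $w$. We use the inequality
$$e^{y-g}\le1+y+y^2-\tfrac16\min(g,1)\qquad(|y|\le1,\ g\ge0).\tag{4}$$

*The lowest $j_1$ levels.* Put $\theta_0=1/(2B^2)$. Consider the statement
$$\mathcal E_w\big[\theta|\beta_w|^2-\min(g_w,1)\big]\le0.\tag{5}$$
It holds at the vertices $u$ with $\theta=\theta_0\mu^{2j_1}$. We show that it passes from the children of $w$ to $w$, with $\theta$ replaced by $\theta\mu^{-2}\le\theta_0$.

Condition on $x_w$. For $|t|\le\sqrt\theta/(12\lambda)$, put
$$y_i=\langle t,\Lambda_i\beta_i\rangle/z_i+\theta|\beta_i|^2/12 .$$
Then $|y_i|\le\sqrt\theta|\beta_i|/4$, and $\mathbb E[y_i+y_i^2]\le\frac7{48}\theta\,\mathbb E|\beta_i|^2$. By (4) and (5), $\mathbb Ee^{y_i-g_i}\le1$ for every observation. Lemma 4.2(b) gives
$$\mathbb E\exp\big(\langle t,\tilde X\rangle+\theta V/(12\lambda^2)-g_w\big)\le1 .$$
Average over $t$ along the positive and negative coordinate directions, and use (2). This yields
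$$c\theta\lambda^{-2}\,\mathbb E[e^{-g_w}|\beta_w|^2]\le\mathbb E[1-e^{-g_w}].$$
We also have $\mathbb E[(1-e^{-g_w})|\beta_w|^2]\le B^2\,\mathbb E[1-e^{-g_w}]$. If $K_0$ is large, these two bounds give (5) with $\theta\mu^{-2}$.

*The transition.* After $j_1$ levels we have (5) with $\theta=\theta_0$. Under an allowed root law $p$, put $z=1+\langle\mathbb E_p\phi,\beta_w\rangle\in[\frac12,2]$. As before $\mathbb E[\beta_w/z]=0$, so $|\mathbb E\beta_w|\le2B\,\mathbb E|\beta_w|^2$. Now (4) gives
$$\mathcal E_w\big[e^{\langle t,\beta_w\rangle-g_w}\big]\le1\quad\text{for all }|t|\le T,\tag{6}$$
with $T=T_0$, a small constant depending on $\pi$.

*The next $j_2$ levels.* We show that (6) passes from the children of $w$ to $w$, with $T\ge T_0$ replaced by $T/\mu$.

Call $Y$ *controlled at $w$* if $\mathcal E_w[e^{Y-g_w}]\le1$. Controlled functions form a convex set, by Hölder's inequality. Suppose $\langle t,Z\rangle$ is controlled for all $|t|\le T$. Averaging the exponentials over coordinate directions shows that $cT\min(|Z|^2,|Z|)$ is controlled.

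In particular $cT|\beta_i|^2$ is controlled at each child $i$. By Lemma 4.2(b), the following are then controlled at $w$:
$$cTV/\lambda^2,\qquad\langle t,X\rangle\ \text{ for }|t|\le T/\lambda,\qquad\text{and hence }\ c(T/\lambda)\min(|X|^2,|X|).$$
By (2), for large $K_0$ and $|t|\le T/\mu$, the function $\langle t,\beta_w\rangle$ is at most an average of three such functions. This proves the step.

Markov's inequality applied to (6) at $v$ finishes the proof. ∎

### 4.3 Proof of Proposition 4.1

In this proof, $O(\cdot)$ hides constants that do not depend on $R$. Take $d_0$ so large that $\mu\le1/(2K_2)$. Put $m=\lceil\sqrt R\rceil$, $j_2=\lceil10\log_2R\rceil$ and $j_1=m-j_2$.

At a leaf, define $f_y=\tau^2+B^2\mathbf 1[|\beta_y|>\tau]$. At a vertex $v$ of height $\eta\ge1$ with children $i$, define
$$f_v=\begin{cases}K_2\lambda^2\sum_if_i,&\eta\le m,\\[2pt](1+1/R)\lambda^2\sum_if_i+R^4\big(\mathbf 1[g_v>1]+e^{-R^2}\big),&\eta>m.\end{cases}$$
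Here $g_v=\mu^{2j_1}\sum_uf_u$, summed over the vertices $m+1$ levels below $v$.

Unrolling the recursion and using regularity gives $f_v\le R^8K_2^m\le\mu^{-2j_1}$. We claim that
$$\mathcal E_v[|\beta_v|^2-f_v]\le0\quad\text{for all }v.$$
This follows by induction from Lemma 4.3. Indeed, for $\eta>m$, Lemma 4.4 applied to each child gives
$$\Pr\big[\max_i|\beta_i|>R^{-6}\big]\le\Pr[g_v>1]+e^{-R^2}.$$

Next we bound $f_v$. Let $N_v$ count the leaves below $v$ with $|\beta_y|>\tau$. Let $a_v$ be the value of the recursion when all indicators are dropped. By regularity,
$$a_v\le3K_2^mR^2\kappa^\eta\tau^2+R^8e^{-R^2}.$$
With $K_3=\max(3,B^2,K_2,2K_0^2)$, we claim that
$$f_v\le a_v+K_3^{\eta+1}\lambda^{2\eta}N_v.\tag{7}$$
This is clear for $\eta\le m$. For $\eta>m$, the terms $a_u$ contribute at most $e^{O(\sqrt R)}\tau^2\le\frac12$ to $g_v$. So, by induction,
$$R^4\,\mathbf 1[g_v>1]\le2R^4\mu^{2j_1}K_3^{\eta-m}\lambda^{2(\eta-m-1)}N_v\le R^{O(1)}2^{-m}K_3^\eta\lambda^{2\eta}N_v\le K_3^\eta\lambda^{2\eta}N_v,$$
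and (7) follows.

Take $K_1=2K_3$. Apply Lemma 4.4 at the root, now with $j_1=j_2=\lceil R^{3/4}\rceil$. If $N_{\rm root}\le\rho d^R$, then (7) gives $g\le e^{O(R^{3/4})}(\kappa^R+2^{-R})\le1$. Hence, for every observation,
$$\Pr\big[|\beta_{\rm root}|>\tau/4,\ N_{\rm root}\le\rho d^R\big]\le K\exp\big(-c\tau2^{R^{3/4}}\big)\le e^{-R^2}.$$
Apply Lemma 4.2(a) to the indicator of this event, and use $|\beta_{\rm root}|\le B$. ∎

## 5 Cones and windows

### 5.1 Cones

The *cone* of a half-edge $h$ is the tree behind $h$, up to depth $R$. It is *regular* if it is regular in the sense of Section 4, with no vertex above depth $R$ left unexpanded. An *exit* is a half-edge $k$ through which a walk takes its $R$-th step. The corresponding leaf is $v(\bar k)$, and the other vertices are *interior*.

An exit is *light* if the cone is regular and $\prod w_u\le2^R$, where the product is over the $R$ interior vertices of its walk. Define
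$$(\mathcal Lf)(h)=d^{-R}\sum_{k\text{ a light exit of }h}f(\bar k).$$
Let $\iota(h)=1$ if the cone is irregular. Otherwise let $\iota(h)$ be $d^{-R}$ times the number of exits that are not light.

Give blank edges the kernel $1$ and other edges the kernel $\mathrm M'$. For a regular cone, let $\psi(h)$ be the function from Proposition 4.1, evaluated at the leaf labels. For an irregular cone, put $\psi(h)=0$. Let $\bar\psi$ be the average of $\psi$ over the marks.

**Lemma 5.1.** *On typical graphs, the row and column sums of $\mathcal L$ are at most $K^R$, and $\|\iota\|_1+\|\bar\psi\|_1\le K^Rd^{-R}$. Moreover, for $f\ge0$,*
$$\|\mathcal Lf\|_2\le K^R\big(\|f\|_1+d^{-R/2}\|f\|_2\big).$$

*Proof.* Let $\mathcal I(h,v)=\mathbf 1[v(h)=v]/w_v$, and let $\bar f(k)=f(\bar k)$, with $\bar f=0$ on dummies. By the definition of lightness,
$$\mathcal Lf\le4^R\,\mathcal IP^{R-1}\mathcal I^\top\bar f.$$
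The row and column sums of $\mathcal I$ are at most $2d+1$, and those of $P$ are at most $2$. By (T3), $\|Pf\|_2\le\|f\|_1+Kd^{-1/2}\|f\|_2$. Iterating gives the claims about $\mathcal L$.

By (T1), it suffices to bound the means of $\iota$ and $\psi$ on the Galton–Watson tree. There, given the shape and the marks, the labels form the broadcast process with the marked kernels. So $\mathbb E\psi\le e^{-R^2}$.

If $Z_j$ is the size of generation $j$, induction gives $\mathbb Ee^{tZ_j/d^j}\le e^{t+t^2}$ for $0\le t\le1$. A union bound shows that the cone is irregular with probability at most $e^{-R^2/2}$.

Finally, let $Z\sim\mathrm{Poisson}(d)$ and $p=\log_2d$. For large $d$ we have $\mathbb E[Z\max(1,(Z+1)/2d)^p]\le2d$. So the expected number of walks with $\prod w_u>2^R$ is at most $2^{-pR}(2d)^R=2^R$. ∎

### 5.2 Windows

Prepend $n$ probes that scan the vertices in order and leave the memory unchanged. Put $\alpha=d^{-3R}$. After padding, divide the probes into $L\le(r+2)/\alpha$ *windows* of $\lceil\alpha n\rceil$ consecutive probes. We consider only times $s\ge n$, and $j_s$ denotes the window containing probe $s$.

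Let $I_s(v)$ be the set of windows that have probed $v$ by time $s$. The *trace* of an edge $uv$ is the nonempty set $I_s(u)\cup I_s(v)$. An edge is *seen by* $C\subseteq[L]$ if its trace meets $C$. Let $\mathbf 1^s_C$ be the indicator of the half-edges of such edges. Define
$$C_s(h)=\{j_s\}\cup\bigcup_{k\text{ a light exit of }h}\operatorname{trace}(k).$$

The next lemma says that the windows reading the exits of a cone see little of the following generation of exits.

**Lemma 5.2.** *On typical graphs,*
$$\frac1n\sum_h\big(\mathcal L^2\mathbf 1^s_{C_s(h)}\big)(h)\le K^Rd^{-R/2}.$$

*Proof.* Write $e_j=\mathbf 1^s_{\{j\}}$. By (T2) and Jensen's inequality, a set of $t$ vertices has total degree at most $t\log(O(n)/t)$. Hence $\|e_j\|_1\le\alpha':=R^2\alpha\le d^{-2R}$.

The window $j_s$ contributes at most $K^R\alpha'$. For any other window, $\mathbf 1[j\in C_s(h)]\le d^R(\mathcal Le_j)(h)$. By Lemma 5.1, these windows contribute at most
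$$d^R\sum_j\|\mathcal Le_j\|_2\|\mathcal L^2e_j\|_2\le d^RK^RL\big(\alpha'+d^{-R/2}\sqrt{\alpha'}\big)\big(\alpha'+d^{-R}\sqrt{\alpha'}\big)\le4K^RL\alpha'd^{-R/2}.$$
Finally, $L\alpha'\le(r+2)R^2$. ∎

## 6 What a small memory can know

The *transcript* $\Pi_s$ consists of:

- the degree sequence;
- the memory at the end of each completed window;
- the sets $I_s(v)$ for all vertices $v$, and $I_s(v(\bar h))$ for all matched half-edges $h$.

Given a degree sequence with $O(n)$ half-edges, there are $e^{o(n\log n)}$ possible transcripts.

An object is *$C$-determined at time $s$* if it is a function of $\Pi_s$, the edges seen by $C$ with their marks, and $O(n^{2/3})$ arbitrary further bits. We always handle the further bits by fixing them and taking a union bound.

**Fact 6.1.** *On typical graphs, $\Pi_s$ is determined by $\Pi_{s+1}$ and $O(\log^2n)$ bits. If $j_{s+1}\in C$, then anything $C$-determined at time $s+1$ is $C$-determined at time $s$.*

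Indeed, degrees are $O(\log n)$, so $O(\log^2n)$ bits describe probe $s+1$ and the edges it reads. The memory after that probe is found by replaying window $j_{s+1}$.

### 6.1 Colorings

For $Q\subseteq[L]$, let $H_Q$ be the set of blank half-edges whose trace at time $s$ is contained in $Q$.

**Lemma 6.2 (Rewiring).** *For every $s$ and $Q$, there is a coloring $c^s_Q$ of $H_Q$ with at most $\sqrt n$ colors, with the following properties.*

*(a) It is a function of $\Pi_s$, the set $H_Q$, and the edges seen by $Q$. The mates of a color class form a color class. At time $s=n$, the color of $k$ is $(I_n(v(k)),I_n(v(\bar k)))$.*

*(b) Consider a decoration determined by the labels, the set of blank half-edges, $\Pi_s$, $c^s_Q$, the edges outside $H_Q$, independent randomness, and $O(n^{2/3})$ further bits. For any local functions $g_1,g_2$ of this decoration,*
$$\frac1n\sum_{k\in H_Q}g_1(k)g_2(\bar k)\approx\frac1n\sum_{k\in H_Q}g_1(k)\operatorname*{avg}_{k'\sim k}g_2(\bar k'),$$
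*where $k'\sim k$ means that $k'$ has the same color as $k$.*

*Proof.* Colors will come with an involution. For a coloring $c$, let $\mathcal M(c)$ be the set of matchings of $H_Q$ that join each color to its image. Start with $c_0(k)=(I_s(v(k)),I_s(v(\bar k)))$, where the involution swaps the coordinates.

*Step 1: the consistent matchings.* Condition on the labels, the set of blank half-edges, $\Pi_s$, and the edges outside $H_Q$. By (1), the matching of $H_Q$ is uniform on the set $E\subseteq\mathcal M(c_0)$ of matchings that produce $\Pi_s$.

Windows outside $Q$ read no edge of $H_Q$. A window in $Q$ can be checked by replaying it from its recorded memory, and rejecting if it leaves its recorded set of probes. So $E$ is determined by $\Pi_s$, $H_Q$, and the edges outside $H_Q$ that are seen by $Q$.

*Step 2: density increments.* Let $D_0=o(n\log n)$ be $n$ plus the logarithm of the number of transcripts. Choose $b_n\to\infty$ and $\eta_n\to0$ so slowly that $4^Lb_n^{2D_0/(\eta_nn)}\le\sqrt n$. A *refinement* of $c$ is a coloring $(c,u,u')$ with $u,u':H_Q\to[b_n]$. Its involution acts on $c$ as before and swaps the last two coordinates.

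While the remaining part $E'$ of $E$ has density at least $e^{-D_0}$ in $\mathcal M(c_0)$, do the following.

1. Start with $c=c_0$.
2. As long as some refinement multiplies the density of $E'$ in $\mathcal M(c)$ by more than $e^{\eta_nn}$, pass to it.
3. Remove the *piece* $E'\cap\mathcal M(c)$ from $E'$, and assign it the coloring $c$.

Each piece takes at most $D_0/(\eta_nn)$ refinements, so it has at most $\sqrt n$ colors. For every refinement $c'$ of its coloring $c$,
$$\Pr_{\rm piece}[\mathcal M(c')]\le e^{\eta_nn}\Pr_{\mathcal M(c)}[\mathcal M(c')].\tag{8}$$

Assign $c_0$ to the leftover matchings. For each possible transcript, the probability of producing it with a leftover matching is at most $e^{-D_0}$. So the leftover has total probability at most $e^{-n}$. At time $n$ we have $E=\mathcal M(c_0)$, and no refinement occurs. This proves (a).

*Step 3: reduction to uniform matchings.* Fix a piece, the independent randomness and the further bits. The decoration is now fixed.

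Let $\theta(k)$ be the symbol of $k$ together with the tree behind $k$, to the depth used by $g_1$ and $g_2$. A matching defines the refinement $c'(k)=(c(k),\theta(k),\theta(\bar k))$. By induction on the depth, every matching in $\mathcal M(c')$ has the same function $\theta$. So these sets $\mathcal M(c')$ partition $\mathcal M(c)$, and both sides of (b) are constant on each of them.

By (8), it suffices to prove (b) for a uniform matching in $\mathcal M(c)$. We may assume that the edges outside $H_Q$ form $o(n)$ short cycles, since otherwise the graph is not typical.

*Step 4: switching.* For $k\sim k'$, a *switch* exchanges the mates of $k$ and $k'$. It preserves the uniform law, and it changes each side of (b) by $O(1/n)$. By Azuma's inequality, it suffices to compare the expectations of the two sides.

Give the pair $(k,k')$ weight equal to the reciprocal of the size of its class. Call two edges *close* if a short walk through vertices of degree at most $R^3$ joins them. Each edge is close to $O(1)$ others. So the pairs whose edges are close, before or after the switch, have expected total weight $O(\sqrt n)$.

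If the edge of $k$ lies on a short cycle through such vertices, then every pair $(k,k')$ is of this kind. So, in expectation, only $O(\sqrt n)$ edges of $H_Q$ lie on such cycles.

Therefore, for all but $o(n)$ of the expected weight, the trees behind $k$ and $\bar k'$ avoid both switched edges. For these pairs the switch turns $g_1(k)g_2(\bar k')$ into $g_1(k)g_2(\bar k)$. Hence the two expectations differ by $o(1)$. ∎

### 6.2 Exposed cones

Fix $s$, a set $C$ of windows, and a half-edge $h$. Put $Q=C_s(h)\setminus C$. An exit of the cone of $h$ is *hidden* if it is light and not seen by $C$.

A blank hidden exit $k$ lies in $H_Q$. Let $\nu_k$ be the distribution of $x_{\bar k'}$ for a uniformly random $k'\sim k$. We call $k$, and its class, *biased* if $|\mathbb E_{\nu_k}\phi|>\tau$. Given the coloring, all the $\nu_k$ are described by $O(\sqrt n\log n)$ bits.

The cone is *exposed* in either of two cases:

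- it is irregular;
- all its hidden exits are blank, and more than $\rho d^R$ of its exits are non-hidden or biased.

Define
$$\Omega(h)=\prod_{k\text{ hidden}}\mathbf 1[k\text{ blank}]\,\frac{\mathrm M(x_k,x_{\bar k})}\sigma,\qquad\chi^s_C(h)=\Omega(h)\,\mathbf 1[\text{exposed}].$$
The function $\chi_C^s(h)$ depends only on the marks of edges with trace contained in $Q$. Let $\bar\chi^s_C$ be its average over the marks, capped at $1$.

If the cone has no repeated vertex, then $\Omega(h)$ has mean $1$ over the marks. So the cap affects only $o(n)$ half-edges. From the definitions,
$$\rho\,\chi^s_C(h)\le\chi^s_C(h)\Big(\iota(h)+(\mathcal L\mathbf 1^s_C)(h)+d^{-R}\#\{\text{biased exits of }h\}\Big).\tag{9}$$

**Lemma 6.3 (Knowledge requires exposure).** *Let $U$ be a set of half-edges, each of which is a dummy or is blank and seen by $C$. Let $(\xi_h)_{h\in U}$ be unit vectors. If $U$ and $\xi$ are $C$-determined at time $s$, then*
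$$\frac1n\sum_{h\in U}\langle\xi_h,\phi(x_h)\rangle\lesssim\frac1n\sum_{h\in U}\Big(\frac\tau4+B\psi(h)+B\chi^s_C(h)\Big).$$

*Proof.* Put $\Xi(h)=\langle\xi_h,\phi(x_h)\rangle-\tau/4-B\psi(h)\le B$. Irregular cones are paid for by $B\chi_C^s$. We discard them, together with the $o(n)$ cones that have a repeated vertex.

*Step 1: pass to blank exits.* Let $\tilde\Xi(h)$ be the average of $\Xi(h)$ over the marks of its hidden exits. Condition on the labels, the graph, and the marks of the edges seen by $C$. This fixes $U$ and $\xi$.

Now $\Xi(h)$ and $\Omega(h)\tilde\Xi(h)$ have the same mean, and each remaining mark affects $O(1)$ cones. By the bounded differences inequality,
$$\frac1n\sum_{h\in U}\Xi(h)\approx\frac1n\sum_{h\in U}\Omega(h)\tilde\Xi(h).$$
An exposed cone contributes at most $B\chi^s_C(h)$ to the sum on the right. It remains to show that the unexposed cones with $\Omega(h)\neq0$ contribute $\lesssim0$.

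*Step 2: average the interior labels.* We claim that each summand may be replaced by its conditional mean given the leaf labels, under the broadcast process with the marked kernels.

Condition on the graph and the marks. Fix the further bits, including those that say which classes are biased. For a large constant $b$, split the cones into $O(b)$ families of at most $n/b$ cones each. Do this so that no cone meets the interior of another cone in its family.

For one family, condition on all labels outside its interiors. If some completion is typical, then $|m_x|=O(1/b)$ for every completion. Each root half-edge is blank or a dummy. So by (1), the interior labels have density at most $e^{O(n/b^2)}$ with respect to the product of the conditioned broadcast processes.

By Hoeffding's inequality, the sum over the family deviates by $\gamma n/b$ with probability at most $\exp(O(n/b^2)-\Omega(\gamma^2n/b))$. Taking $b$ large proves the claim.

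*Step 3: average the hidden leaf labels.* Group the cones according to $Q=C_s(h)\setminus C$. The edges seen by $C$ lie outside $H_Q$, so $U$ and $\xi$ are permitted in the decoration of Lemma 6.2.

Apply that lemma once for each position of a hidden exit $k$ in the cone and each label $a$. Take $g_2(\bar k)=\mathbf 1[x_{\bar k}=a]$. Let $g_1(k)$ be the sum, over the cones having $k$ in that position, of the current summand with the label of that leaf set to $a$. This replaces the labels of the hidden leaves by independent samples from the $\nu_k$.

*Step 4: the sign.* The hidden exits are blank, so the normalizing constant in Step 2 does not depend on the hidden leaf labels. The weight $\Omega$ puts a factor $\mathrm M$ on each hidden exit. In the average defining $\tilde\Xi$, this factor times the probability of the mark equals $\sigma\cdot1$ for a blank edge and $(1-\sigma)\mathrm M'$ otherwise.

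So each resulting summand is a nonnegative combination of terms $\mathbb E[\ell\,\Xi]$, one for each marking of the hidden exits. Here the expectation is over the marked broadcast process. The rectangle $\ell$ has factor $\nu_k/\pi$ at each hidden leaf, and the indicator of the true label at every other leaf.

Since the cone is not exposed, $\ell$ satisfies the hypothesis of Proposition 4.1. Hence each term is at most $0$. ∎

## 7 Proof of the main theorem

For $s'\in\{s,s+1\}$, define
$$b^{s',s}(h)=\big(\mathcal L\bar\chi^s_{C_{s'}(h)}\big)(h),\qquad\Phi_s=\|b^{s,s}\|_1 .$$
Thus $b^{s,s}(h)$ measures how many cones hanging from the cone of $h$ are exposed to the windows that read its exits.

### 7.1 Exposure propagates

Let $N'$ be a second marking, independent of the first given the labels and the graph. A weight $\omega(h)\ge0$ is *admissible for $(C,s')$* if both of the following hold:

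- it is a function of the labels, the graph and $N'$;
- it can be computed from the symbol of $h$ and a bounded-depth part of the tree behind $\bar h$. The decoration consists of the labels and of symbols that are $C$-determined at time $s'$ with respect to $N'$.

**Lemma 7.1.** *If $\omega$ is admissible for $(C,s')$, or is the average over $N'$ of such a weight, then*
$$\langle\omega,\bar\chi^{s'}_C\rangle\lesssim K^R\big\langle\omega,\ \bar\chi^{s'}_C\,b^{s',s}+\iota+\mathcal L\bar\psi+\mathcal L\mathbf 1^{s'}_C\big\rangle .$$

*Proof.* It suffices to treat an admissible $\omega$. We may restrict to those $h$ for which $C_{s'}(h)$ equals a fixed set $C'$. Put $Q=C'\setminus C$, $\chi=\chi^{s'}_C$ and $g=\psi+\chi^s_{C'}$.

Consider the biased classes of $c^{s'}_Q$ on whose mates $g$ has average less than $\tau/(4B)$. Let $U$ be the set of these mates. For $h\in U$, let $\xi_h$ be the direction of the mean of $\phi$ over the class of $h$.

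Since $j_{s'}\in C'$, Fact 6.1 shows that $U$ and $\xi$ are $C'$-determined at time $s$. Lemma 6.3 gives $\tau|U|/n\lesssim\tau|U|/(2n)$. Hence $|U|/n\approx0$.

Next apply Lemma 6.2 to $c_Q^{s'}$, with $g_2=g$ and
$$g_1(k)=\sum_{h:\ k\text{ is a biased exit of }h}\omega(h)\chi(h)\big/\mathrm M(x_k,x_{\bar k}).$$
The division removes the dependence on $x_{\bar k}$, so $g_1$ is a local function of $k$.

The decorations are permitted, for two reasons. First, $\omega$ uses edges seen by $C$, and these lie outside $H_Q$. Second, $g$ uses colorings $c^s_{Q'}$ with $Q'\cap C'=\emptyset$. These depend on $\Pi_s$ and on edges seen by $Q'$, which also lie outside $H_Q$.

Outside a negligible set, the mates of a biased class have average $g$ at least $\tau/(4B)$. Also $\mathrm M$ takes values in $[\frac12,2]$. We obtain
$$\frac1n\sum_h\omega(h)\chi(h)\,d^{-R}\#\{\text{biased exits of }h\}\lesssim\frac{16B}\tau\langle\omega\chi,\mathcal Lg\rangle .$$

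Combine this with (9), and average over the first marking. The functions $\chi(h)$ and $\chi^s_{C'}$ depend on disjoint sets of marks, so the average of their product factors. For the term with $\psi$, use $\chi\le\Omega$. Away from short cycles, $\Omega(h)$ is independent of $\psi(\bar k)$ for each exit $k$. Finally, $16B/(\tau\rho)\le K^R$. ∎

### 7.2 The recursion

**Lemma 7.2.** *There is $K_*=K_*(\pi)$ such that $\Phi_{s+1}\lesssim K_*^R(\Phi_s^2+d^{-R/2})$.*

*Proof.* Define
$$\omega_C(h)=\sum_{h_0:\,C_{s+1}(h_0)=C}\mathcal L(h_0,h),\qquad y=\sum_C\omega_C\,\bar\chi^{s+1}_C .$$
Then $\|y\|_1=\Phi_{s+1}$ and $0\le y\le K^R$. Each $\omega_C$ is admissible for $(C,s+1)$. Sum Lemma 7.1 over $C$, and bound its last three terms by Lemmas 5.1 and 5.2. This gives
$$\Phi_{s+1}\lesssim K^R\big(\langle y,b^{s+1,s}\rangle+d^{-R/2}\big).$$

Now put
$$\omega'_C(h')=\sum_{h:\,C_{s+1}(h)=C}y(h)\,\mathcal L(h,h').$$
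Then $\langle y,b^{s+1,s}\rangle=\sum_C\langle\omega'_C,\bar\chi^s_C\rangle$ and $\sum_C\omega'_C=\mathcal L^\top y$.

Up to $o(1)$ in $\|\cdot\|_1$, the weight $\omega'_C$ is the average over $N'$ of the same expression with each $\bar\chi^{s+1}$ replaced by $\chi^{s+1}$ computed from $N'$. That expression uses only colorings $c^{s+1}_{Q}$ with $Q\subseteq C$, and it vanishes unless $j_{s+1}\in C$. By Fact 6.1, it is admissible for $(C,s)$.

Apply Lemma 7.1 again, using $\bar\chi\le1$, $y\le K^R$ and $\mathbf 1^s_C\le\mathbf 1_C^{s+1}$. We get
$$\Phi_{s+1}\lesssim K^R\big(\langle y,\mathcal Lb^{s,s}\rangle+d^{-R/2}\big).$$
We have $\|y\|_2^2\le K^R\Phi_{s+1}$. By Lemma 5.1, $\|\mathcal Lb^{s,s}\|_2\le K^R(\Phi_s+d^{-R/2})$. The lemma follows from the Cauchy–Schwarz and AM–GM inequalities. ∎

### 7.3 Proof of Theorem 1.3

At time $n$, each color class consists of the blank half-edges between two fixed sets of vertices. The blank edges form a graph that is independent of the labels. By a variance bound, the expected number of half-edges in biased classes is $O(\sqrt n)$.

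Together with (9) and Lemmas 5.1 and 5.2, this shows that $\Phi_n\le K^Rd^{-R/2}+o(1)$ with high probability. This event does not depend on the advice.

Choose $d_0$ so that $d_0^{1/6}$ exceeds twice this constant $K$, and also exceeds $2K_*$. Then $\Phi_n\le d^{-R/3}$ with high probability. By Lemma 7.2, on typical graphs $\Phi_s\le d^{-R/3}$ implies $\Phi_{s+1}\le d^{-R/3}$, except with probability $e^{-\Omega(n)}$.

Take a union bound over the $O(n)$ times and the $2^{o(n)}$ advice strings. With high probability, $\Phi_s\le d^{-R/3}$ at the final time $s$, for every advice string.

The output $W$ is a function of the final transcript. Apply Lemma 6.3 with $C=\emptyset$. Take $U$ to be the dummies at the vertices of $W$, and take every $\xi_h$ to be the direction of $\sum_{v\in W}\phi(x_v)$. Average over the marks, and then apply Lemma 7.1 with $\omega\equiv1$. This gives
$$\operatorname{adv}(W)\lesssim\frac\tau4+B\|\bar\psi\|_1+B\|\bar\chi^s_\emptyset\|_1\lesssim\frac\tau4+K^R\big(\Phi_s+d^{-R}\big).$$
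This too holds simultaneously for all advice strings. So, with high probability,
$$\operatorname{adv}(W)\le\exp(-R^{2/3})+K^Rd^{-R/3}.$$
Increase $d_0$ so that $d_0^{1/3}\ge2K$. The right side is then less than $\varepsilon$ for large $R$.

All failure events above have probability $o(1)$ on typical graphs under the Poisson law. By Section 3, the conclusion transfers to the block model. ∎

## Appendix A. Recovery above the threshold

We prove Proposition 1.4. Let $\varphi$ be the coordinate of $\phi$ with eigenvalue $\lambda_2$, and put $\kappa_0=d\lambda_2^2>1$. The advice lists the labels of the first $\delta'n$ vertices, where $\delta'=\delta/\lceil\log_2q\rceil$. For a constant $t$, define
$$Z_v=\frac1{\delta'(d\lambda_2)^t}\sum_{u\text{ advised},\ \operatorname{dist}(u,v)=t}\varphi(x_u).$$
On the limiting tree, $\mathbb E[Z\varphi(x_{\rm root})]=1$. Summing over the last common ancestor of two leaves gives
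$$\mathbb EZ^2=\sum_{j<t}\kappa_0^{-j}+\frac1{\delta'\kappa_0^t}\le\Gamma:=1+\frac{\kappa_0}{\kappa_0-1},$$
once $t$ is large.

Clip $Z$ to $[-2B\Gamma,2B\Gamma]$. This reduces its correlation with $\varphi(x_{\rm root})$ by at most $\frac12$. Hence some threshold $z$ in this interval satisfies
$$\mathbb E\big[\mathbf 1[Z>z]\,\varphi(x_{\rm root})\big]\ge\frac1{8B\Gamma}.$$

Output the vertices with $Z_v>z$, skipping those whose radius-$t$ ball is larger than a sufficiently large constant. This takes $O(n)$ probes and $O(n)$ bits of memory. By local convergence, with high probability the advantage is at least $1/(16qB^2\Gamma)$, which does not depend on $\delta$. ∎
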